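\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dw}{\operatorname{Diff}^1_\omega(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Ph}{P^{\mathrm{hyp}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\title[Entropy of generic symplectic diffeomorphisms]{An exact formula for the topological entropy of generic symplectic diffeomorphisms}
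\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the topological entropy of a $C^1$-generic symplectic diffeomorphism, in every dimension and with no hypothesis on dominated splittings. It is the maximum, over invariant measures, of the unstable entropy plus the sum of the positive center Lyapunov exponents. It is also the supremum of the entropies of horseshoes, and the generic diffeomorphism is a continuity point of the entropy. Finally, generically, the stable and unstable entropies of every invariant measure coincide.
\end{abstract}

\maketitle

\section{Introduction}

Topological entropy measures how fast the number of distinguishable orbits grows with time. Let $r(n,\eps)$ be the largest number of orbit segments of length $n$, any two of which are at some moment more than $\eps$ apart. Then
\[
h(f)=\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log r(n,\eps).
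\]
Lyapunov exponents bound this number from above, through Ruelle's inequality, and horseshoes bound it from below. We show that for $C^1$-generic symplectic diffeomorphisms a refinement of the first bound meets the second. This gives a formula for the entropy (Theorem~\ref{A}), its generic continuity (Theorem~\ref{B}), and a formula for each invariant measure (Theorem~\ref{C}).

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2d$, and $\cM(f)$ is the set of invariant probability measures of $f\in\dw$. A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set.

\subsection{From lower estimates to a formula}

Newhouse \cite{N} bounded the entropy of a generic non Anosov area preserving diffeomorphism from below by the positive exponent of any hyperbolic periodic orbit. Catalan and Tahzibi \cite{CT} showed that this bound is sharp on surfaces, and extended it to all dimensions.

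\begin{theorem}[Catalan--Tahzibi]\label{CTthm}
If $f\in\dw$ is generic and not Anosov, then $h(f)$ is at least the smallest positive Lyapunov exponent of every hyperbolic periodic orbit.
\end{theorem}

Later results depend on the dominated splittings of $f$. By \cite{BV}, every $f\in\dw$ has a unique partially hyperbolic splitting
\[
TM=E^s\oplus E^c\oplus E^u,\qquad \dim E^s=\dim E^u=u(f),
\]
with $u(f)$ as large as possible. The bundle $E^c$ is symplectic and has no dominated splitting. We allow the extreme cases $u(f)=0$ (no dominated splitting) and $u(f)=d$ (Anosov). For $\mu\in\cM(f)$, let $\chi^c(\mu)$ be the integral of the sum of the positive Lyapunov exponents in $E^c$. Let $h^u_\mu(f)$ be the entropy of $\mu$ along the foliation tangent to $E^u$ \cite{HHW,Ya}, with $h^u_\mu=0$ if $u(f)=0$.

Catalan and Horita \cite{CH} improved Theorem~\ref{CTthm} by using the largest center exponent. Buzzi, Crovisier and Fisher \cite{BCF} obtained the generic bound $h(f)\ge\sup_O\chi^c(\mu_O)$, where $\mu_O$ is the measure on a periodic orbit $O$. When $u(f)=0$ this is an equality, as proved by them and by Catalan \cite{Ca}. When $0<u(f)<d$ it can be far from the truth. For instance, near the product of an Anosov map $A$ with the identity, the center exponents are small while the entropy is at least $h(A)$. To our knowledge no generic formula was known in this range. Our main result covers all cases.

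\begin{mainthm}\label{A}
There is a residual set $\cR\subset\dw$ such that every $f\in\cR$ satisfies
\[
h(f)=\max_{\mu\in\cM(f)}\big(h^u_\mu(f)+\chi^c(\mu)\big)=\sup\{h(f|\Gamma):\Gamma\text{ is a horseshoe}\}.
\]
\end{mainthm}

Restricting the maximum to periodic measures gives all the lower bounds above. Upper bounds in this spirit appear in \cite{HSX,Sa,HHW}. The main point of Theorem~\ref{A} is the lower bound, in which the strong and the center contributions add up. The second equality answers, for symplectic diffeomorphisms, a question of \cite[Section 1.2]{BCF} on generic maps with a dominated splitting.

\subsection{Regularity of entropy}

Entropy is not upper semicontinuous on $\dw$, as shown in \cite{CT}. That paper leaves open whether the points of semicontinuity are generic. Generic continuity was proved in \cite{BCF} in the absence of a dominated splitting. We remove this hypothesis.

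\begin{mainthm}\label{B}
The function $h:\dw\to\R$ is continuous at every $f\in\cR$.
\end{mainthm}

\begin{question}
Is the generic volume preserving diffeomorphism of a manifold of dimension at least three a continuity point of the entropy?
\end{question}

We do not settle this. Our proof uses that the generic symplectic map has a single non-hyperbolic bundle, with symmetric exponents.

\subsection{Entropy of invariant measures}

The quantity maximized in Theorem~\ref{A} is the upper semicontinuous envelope of the metric entropy.

\begin{mainthm}\label{C}
For every $f\in\cR$ and every $\mu\in\cM(f)$,
\[
h^u_\mu(f)+\chi^c(\mu)=\limsup_{\nu\to\mu}h_\nu(f),
\]
where $\nu$ ranges over $\cM(f)$ and $\nu=\mu$ is allowed.
\end{mainthm}

\begin{corollary}
For generic $f\in\dw$ and every $\mu\in\cM(f)$, the stable entropy $h^u_\mu(f^{-1})$ equals the unstable entropy $h^u_\mu(f)$.
\end{corollary}

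\begin{proof}
Take $f$ with $f,f^{-1}\in\cR$. Neither $h_\nu$ nor $\chi^c$ changes when $f$ is replaced by $f^{-1}$, the latter because $E^c$ is symplectic.
\end{proof}

The proofs go as follows. The maximum in Theorem~\ref{A} is a growth rate along the \emph{worst} unstable leaf, and it is upper semicontinuous in $f$. We show that after a small random perturbation of a smooth map, no leaf grows much faster than the \emph{average} leaf, unless the center exponents alone account for the growth. The average is controlled by the entropy, through Yomdin's theory. We then turn the entropy of a smooth map into a horseshoe, even when some exponents vanish. The exceptional case is handled by the horseshoes of \cite{BCF}.

Section~2 contains the definitions and the upper bound. In Section~3 we state three perturbation results and deduce the theorems. The main one is proved in Section~4, and the other two in Section~5.

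\section{Unstable entropy and center Lyapunov exponents}

\subsection{Preliminary definitions}\label{prelim}

The function $u(\cdot)$ is lower semicontinuous, so it is locally constant on an open dense set $\cO\subset\dw$. We fix a continuous function $\psi:M\to\R$ and write $S_n\psi$ for its Birkhoff sums. The case $\psi=0$ suffices for Theorems~\ref{A} and~\ref{B}. Let $P(f)=P(f,\psi)$ be the topological pressure, and let $\Ph(f)$ be the supremum of the pressures of the horseshoes of $f$. By structural stability, $\Ph$ is lower semicontinuous.

Let $f\in\cO$ with $u=u(f)\ge1$, and put $E^{cs}=E^s\oplus E^c$. Choose a smooth adapted metric \cite{Go} in which $E^u$ and $E^{cs}$ are almost orthogonal. We write $\dist^u$ for the distance in unstable leaves, and $W^u_g(x,\rho)$ for the closed ball in a leaf of $g$. There are a neighborhood $\cN_0\subset\cO$ of $f$, constants $\lambda\in(0,1)$ and $L>\max(2,e^{\|\psi\|})$, a narrow cone field $\mathcal C$, a radius $\rho_0$ much smaller than the size of local leaves, and positive functions $\alpha,\beta$ with $\alpha\le\min(\lambda\beta,L)$, such that every $g\in\cN_0$ satisfies $\|Dg^{\pm1}\|<L$ and the following.

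\begin{itemize}
\item[(U1)] $E^u_g\subset\mathcal C$, and $Dg$ preserves $\mathcal C$ and expands its vectors by at least $\lambda^{-1}$. On local leaves, $\dist\ge\frac{1+\lambda}2\dist^u$.
\item[(U2)] For $y\in B(x,10\rho_0)$,
\[
\dist(gy,W^u_{g,loc}(gx))\le\alpha(x)\dist(y,W^u_{g,loc}(x)).
\]
If $y,y'\in B(x,10\rho_0)$ are on one local leaf, then $\dist^u(gy,gy')\ge\beta(x)\dist^u(y,y')$.
\end{itemize}

For a linear map $A$, let $\|\wedge A\|\geq 1$ be its norm on the full exterior algebra, that is, the product of the singular values larger than $1$. Put
\[
\Phi_n(x)=\|\wedge Dg^n(x)\|,\qquad \varphi_n(x)=\|\wedge (Dg^n|E^{cs}_x)\|,\qquad w_n=\varphi_ne^{S_n\psi},
\]
and $J^u_n(x)=\Jac(Dg^n|E^u_x)$. We show $g$ in the notation when needed. These cocycles are submultiplicative. Since the angle between $E^u$ and $E^{cs}$ is bounded below, there is $C_0$ such that
\begin{equation}\label{compare}
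C_0^{-1}J^u_n\varphi_n\le\Phi_n\le C_0J^u_n\varphi_n\qquad(g\in\cN_0,\ n\ge1).
\end{equation}

A subset $E$ of a leaf is \emph{$n$-separated} if $\dist^u(g^ny,g^ny')\ge\rho_0$ for distinct $y,y'\in E$. Define
\[
Z_n(g,x)=\sup\Big\{\sum_{y\in E}w_n(y):E\subset W^u_g(x,\rho_0)\text{ is $n$-separated}\Big\}
\]
and $Z_n(g)=\sup_xZ_n(g,x)$. Leaves vary continuously and the conditions on $E$ are closed. Hence these functions are upper semicontinuous in $(g,x)$ and in $g$.

We will often \emph{group $E$ at time $k$}. Choose $z\in E$ with largest $w_k$, and let its group consist of the $y\in E$ with $\dist^u(g^ky,g^kz)<\rho_0$. Remove this group and repeat. The chosen points, called leaders, are $k$-separated, and each has the largest $w_k$ in its group. The image of a group under $g^k$ lies in $W^u_g(g^kz,\rho_0)$. It follows that
\begin{equation}\label{submult}
Z_{k+n}(g,x)\le Z_k(g,x)\,Z_n(g).
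\end{equation}
If $m$ divides $n$, put $w^m_n(y)=\prod_{i<n/m}w_m(g^{im}y)$. Repeated grouping gives, for every $n$-separated $E\subset W^u_g(x,\rho_0)$,
\begin{equation}\label{block}
\sum_{y\in E}w^m_n(y)\le Z_m(g)^{n/m}.
\end{equation}
Define
\[
P^*(g)=\inf_{n\geq1}\frac1n\log Z_n(g),\qquad P^c(g)=\inf_{n\geq1}\frac1n\log\max w_n .
\]
Both infima are limits, both functions are upper semicontinuous, and $P^c\le P^*$. If $u(f)=0$ we use any metric and set $P^*=P^c$. By the variational principle for subadditive sequences \cite{Sc},
\begin{equation}\label{Pc}
P^c(g)=\max_{\mu\in\cM(g)}\Big(\chi^c(\mu)+\int\psi\,d\mu\Big),
\end{equation}
and the maximum is attained at an ergodic measure.

\subsection{A variational principle}

We use the following facts about $C^1$ partially hyperbolic maps \cite{HHW,HWZ}. The function $\mu\mapsto h^u_\mu$ is affine and upper semicontinuous. For continuous $\phi$, the number $\max_\mu(h^u_\mu+\int\phi\,d\mu)$ equals the unstable pressure
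\[
P^u(\phi)=\sup_x\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log\sup_E\sum_{y\in E}e^{S_n\phi(y)},
\]
where $E$ ranges over subsets of $W^u(x,\rho_0)$ that are $(n,\eps)$-separated for $\dist^u$.

\begin{lemma}\label{vp}
For $g\in\cO$, we have $P^*(g)=\max_{\mu}\big(h^u_\mu(g)+\chi^c(\mu)+\int\psi\,d\mu\big)$.
\end{lemma}

\begin{proof}
Assume $u\ge1$ and let $\psi_m=\frac1m\log w_m$. If $m$ divides $n$, the inequality of arithmetic and geometric means gives
\[
e^{S_n\psi_m(y)}\le\frac1m\sum_{i<m}w^m_n(g^iy).
\]
If $E$ is $(n,\eps)$-separated and $i<m$, then $g^iE$ splits into a number of $n$-separated subsets of $\rho_0$-balls that is bounded independently of $n$. So \eqref{block} gives $P^u(\psi_m)\le\frac1m\log Z_m$.

Conversely, let $P'<P^*$. We claim that some $x$ has $Z_n(g,x)\ge e^{nP'}$ for all $n\geq1$. (A similar exchange of supremum and limit is made for volume growth in \cite{Za}.) Otherwise, by semicontinuity and compactness, there is $n_0$ such that every $x$ has $Z_n(g,x)<e^{nP'}$ for some $1\leq n\le n_0$. Then \eqref{submult} gives $Z_k\le\max_{1\leq n\le n_0}e^{nP'}Z_{k-n}$ for $k>n_0$, so $P^*\le P'$, a contradiction. By subadditivity, $\log w_n\le S_n\psi_m+C(m)$. Hence $P^u(\psi_m)\ge P'$.

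Thus $P^*=\lim_mP^u(\psi_m)$. Along $m=2^k$, the upper semicontinuous functions $\mu\mapsto h^u_\mu+\int\psi_m\,d\mu$ decrease to $h^u_\mu+\chi^c(\mu)+\int\psi\,d\mu$. By compactness of $\cM(g)$, their maxima converge to the maximum of the limit.
\end{proof}

\subsection{An upper bound for the pressure}

For $C^{1+\alpha}$ maps the next proposition follows from \cite[Corollary A.1]{HHW}. We need it for $C^1$ maps.

\begin{proposition}\label{upper}
For every $f\in\cO$, we have $P(f)\le P^*(f)$.
\end{proposition}

\begin{proof}
For $u=0$ this is Ruelle's inequality. Otherwise fix a large $m$ and let $F=f^m$. Below, $C$ does not depend on $m$. In the exponential chart at $z$, call $E^u_z$ horizontal and $E^{cs}_z$ vertical. Take $\rho\ll\rho_0$ so small that, on balls of radius $100\rho$, the map $F$ read in the charts at $z$ and $Fz$ is $\frac1{100}$-close to $DF(z)$ in $C^1$, and $S_m\psi$ varies by at most $1$. Fix an integer $N$, then a small $\gamma>0$, then a much smaller $r>0$.

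A \emph{disc at $z$} is a $C^1$ graph over the horizontal ball of radius $10\rho$ that meets $B(z,2\rho)$ and makes an angle at most $\gamma$ with $E^u$ everywhere. Its \emph{tube} is the set of points of $B(z,\rho)$ at vertical distance less than $r$ from it.

\smallskip\noindent\emph{Claim.} If $\mathcal T$ is a tube at a point of $B(z,2\rho)$, then $F(\mathcal T)\cap B(Fz,\rho)$ is covered by at most $C\varphi_m(z)$ tubes at $Fz$.

\smallskip
In the chart at $z$, a point of $\mathcal T$ has the form $x=y+v$. Here $v$ is vertical, $|v|<2r$, and $y$ lies in a part of the disc that is a graph over the horizontal ball of radius $7\rho$. If $Fx\in B(Fz,\rho)$, the image of this part contains a graph $\Delta$ over the ball of radius $10\rho$, making an angle at most $\gamma/2$ with $E^u$. The vertical displacement of $Fx$ from $\Delta$ differs from $DF(z)v$ by less than $r/2$. The ellipsoid formed by the vectors $DF(z)v$ has an $r/2$-net with at most $C\varphi_m(z)$ elements. As $r$ is small, the translates of $\Delta$ by these elements make an angle at most $\gamma$ with $E^u$. Their tubes prove the claim.

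As $\gamma\to0$, discs accumulate only on pieces of leaves, because $E^u$ is uniquely integrable. So we may assume that every tube $\mathcal T$ lies within $\rho L^{-mN}/10$ of some $W^u(x,\rho_0)$. Take a maximal $E\subset W^u(x,\rho_0)$ such that $F^NE$ is $\rho/4$-separated in its leaf. For each $y\in\mathcal T$ there is $z\in E$ with $\dist(F^ky,F^kz)<\rho$ for $0\le k\le N$.

Apply the claim $N$ times along the orbit of each $z$. This splits $\mathcal T$ into sets $Y$ such that $F^NY$ lies in a tube and $F^kY$ has diameter at most $2\rho$ for $k\le N$. By \eqref{block},
\[
\sum_Y\sup_Ye^{S_{mN}\psi}\le C^N\sum_{z\in E}w^m_{mN}(z)\le C'(CZ_m)^N,
\]
where $C'$ depends on $\rho$ but not on $N$. Cover $M$ by finitely many tubes and iterate. The pressure of $f$ at scale $4\rho L^m$ is then at most $\frac1m\log(CZ_m)+\frac1{mN}\log C'$. Let $N\to\infty$, then $\rho\to0$, then $m\to\infty$.
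\end{proof}

\section{Entropy formula for symplectomorphisms}

We now state three perturbation results. All limits of diffeomorphisms in them are taken in $\dw$.

\begin{proposition}[Main technical proposition]\label{main}
Let $f\in\cO$ be a continuity point of $P^*$ with $P^c(f)<P^*(f)$. Then
\[
\liminf_{f_0\to f,\ f_0\in C^\infty}P(f_0)\ge P^*(f).
\]
\end{proposition}

\begin{proposition}\label{horse}
Let $f\in\dw$ be $C^\infty$, and let $\mu$ be ergodic with $h_\mu(f)>0$. Then $\limsup_{g\to f}\Ph(g)\ge h_\mu(f)+\int\psi\,d\mu$.
\end{proposition}

The measure $\mu$ may have zero exponents here. For hyperbolic measures, Katok's theorem \cite{Ka} gives the conclusion with no perturbation.

Let $s^c(g)$ be the supremum of $\chi^c(\mu_O)+\int\psi\,d\mu_O$ over the hyperbolic periodic orbits $O$ of $g$. It is lower semicontinuous on $\cO$. The third result is a symplectic variant of \cite[Proposition 6.1]{AbBC}.

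\begin{proposition}\label{periodic}
For every $f\in\cO$, we have $\limsup_{g\to f}s^c(g)\ge P^c(f)$.
\end{proposition}

We also use three published results.
\begin{itemize}
\item[(i)] $C^\infty$ maps are dense in $\dw$ \cite{Ze}.
\item[(ii)] For generic $f\in\dw$, the homoclinic class of every hyperbolic periodic orbit is $M$ \cite{ArBC}.
\item[(iii)] \cite[Main Theorem Revisited]{BCF} Given $f\in\dw$ and a neighborhood $\cU$, there are $N,T$ with the following property. Let $O$ be a periodic orbit of period at least $T$ over which $E^c\neq0$ has no $N$-dominated splitting. Then some $g\in\cU$ has a horseshoe of entropy at least $\chi^c(\mu_O)$. The horseshoe and the support of $g\circ f^{-1}$ can be taken arbitrarily close to $O$.
\end{itemize}

\subsection{Proof of Theorems \ref{A} and \ref{B}}

Fix a countable dense set of functions $\psi$ containing $0$. Let $\cR$ be the set of $f\in\cO$ that satisfy (ii) and are continuity points of $P^*$, $\Ph$ and $s^c$ for each of these $\psi$. This set is residual, by semicontinuity. We prove that for $f\in\cR$ and every continuous $\psi$,
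\begin{equation}\label{equal}
\Ph(f,\psi)=P(f,\psi)=P^*(f,\psi).
\end{equation}
The three terms are $1$-Lipschitz in $\psi$, so we may take $\psi$ in the countable set. By Proposition~\ref{upper}, it remains to show that $\Ph(f)\ge P^*(f)$.

\smallskip\noindent\emph{Case 1: $P^c(f)<P^*(f)$.} By (i) and Proposition~\ref{main}, there are smooth $f_k\to f$ and ergodic $\mu_k\in\cM(f_k)$ with
\[
\liminf_k\Big(h_{\mu_k}(f_k)+\int\psi\,d\mu_k\Big)\ge P^*(f).
\]
We have $\int\psi\,d\mu_k\le P^c(f_k)$, and $P^c$ is upper semicontinuous. So $h_{\mu_k}(f_k)>0$ for large $k$. Proposition~\ref{horse} and the continuity of $\Ph$ at $f$ give $\Ph(f)\ge P^*(f)$.

\smallskip\noindent\emph{Case 2: $P^c(f)=P^*(f)$.} By Proposition~\ref{periodic} and continuity, $s^c(f)\ge P^*(f)$. So it suffices to show that $\Ph(f)\ge\chi^c(\mu_O)+\int\psi\,d\mu_O$ for each hyperbolic periodic orbit $O$. By (ii), $O$ lies in horseshoes $\Gamma_k$ converging to $M$ in the Hausdorff topology. If $E^c=0$, we are done.

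Otherwise we argue as in \cite{BCF}. On $\Gamma_k$, the function $\chi^c$ is the integral of a continuous function, namely the logarithm of the full unstable Jacobian minus $\log J^u_1$. Hence there are periodic orbits $O_k\subset\Gamma_k$ converging to $M$, with $\mu_{O_k}\to\mu_O$ and $\chi^c(\mu_{O_k})\to\chi^c(\mu_O)$. Their periods tend to infinity. For fixed $N$ and large $k$, the bundle $E^c$ has no $N$-dominated splitting over $O_k$, since such splittings would pass to the limit $M$. Now apply (iii). The invariant measures of the resulting horseshoe are as close to $\mu_{O_k}$ as we wish. Continuity of $\Ph$ at $f$ completes the proof of \eqref{equal}.

\smallskip
Take $\psi=0$. Theorem~\ref{A} follows from \eqref{equal} and Lemma~\ref{vp}. On $\cO$ we have $\Ph\le h\le P^*$, and the two outer functions are continuous and equal at $f$. This proves Theorem~\ref{B}.\qed

\subsection{Proof of Theorem \ref{C}}

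The functions $\mu\mapsto h^u_\mu+\chi^c(\mu)$ and $\mu\mapsto\limsup_{\nu\to\mu}h_\nu$ are concave and upper semicontinuous on $\cM(f)$. By the Hahn--Banach theorem, a function $H$ with these properties is determined by the numbers $\max_\mu(H(\mu)+\int\psi\,d\mu)$, for $\psi$ continuous. For the first function this number is $P^*(f,\psi)$, by Lemma~\ref{vp}. For the second it is $P(f,\psi)$, by the variational principle. They agree by \eqref{equal}.\qed

\section{Random symplectic perturbations: proof of Proposition \ref{main}}

The proof compares two estimates for a random variable $X$. If $P^*$ does not drop under a perturbation, then some leaf grows fast in $q$ unrelated places, and $X$ is large. On the other hand, these places receive independent random displacements, so the mean of $X$ is controlled by volume growth. The use of many simultaneous coincidences is in the spirit of the transversality arguments of Tsujii \cite{Ts} and Moreira \cite{Mo}.

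Write $\Psi_n=\Phi_ne^{S_n\psi}$. We need a uniform version of one half of Kozlovski's formula \cite{Ko}.

\begin{lemma}\label{yomdin}
Let $f_0$ be $C^\infty$ with $\|Df_0\|<L$, and let $K\ge1$ and $\eps>0$. There is $C$ such that for all $g$ in a $C^K$-neighborhood of $f_0$ and all $n$,
\[
\int_M\Psi_n(g,x)\,dx\le C\exp n\Big(P(f_0)+\frac{4d\log L}K+\eps\Big).
\]
\end{lemma}

\begin{proof}
Fix a finite atlas. Yomdin's local estimate \cite{Yo,Gr} says the following. For all small $\rho$ there is $C$ such that, for every coordinate disc $\sigma$ of any dimension and every Bowen ball $B$ of $g$ of length $n$ and radius $\rho$,
\[
\operatorname{vol}g^n(\sigma\cap B)\le C\exp n\Big(\frac{4d\log L}K+\frac\eps2\Big).
\]
The constants depend on $g$ only through $L$ and a bound for its $C^K$ norm. Up to a constant, $\Phi_n$ is at most the sum of the Jacobians of $g^n$ on the coordinate planes. By Fubini's theorem, $\int_B\Phi_n$ satisfies the same bound.

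Choose an open cover of diameter less than $\rho$ and an integer $m$ such that its $m$-th dynamical refinement for $f_0$ has a subcover with $\sum\sup e^{S_m\psi}<e^{m(P(f_0)+\eps/2)}$. This persists for $g$ close to $f_0$. By submultiplicativity, $M$ is covered by sets contained in Bowen balls of $g$ of length $n$, with $\sum\sup e^{S_n\psi}\le Ce^{n(P(f_0)+\eps/2)}$. Sum over these sets.
\end{proof}

\subsection*{Step 1: the constants and the random family}

The hypothesis implies $u\ge1$, so we use the setting of \S\ref{prelim}. Put $P_*=P^*(f)$ and take any $\delta>0$ with $P^c(f)<P_*-\delta$. Choose integers $T\ge3$ and $K\ge2$ with $\lambda^T\le L^{-3}$ and $4d\log L/K<\delta/4$. Put
\[
C_1=\big(2d(K+3)+(2d+2)T\big)\log L.
\]
Choose an integer $A>\max(2T,\,5d+2,\,4C_1/\delta)$, and then $\eps>0$ with $4A\eps<\delta$ and $5\eps<\log L$.

Take $m$ with $C_0\le e^{\eps m}$, $Z_m(f)<e^{m(P_*+\eps)}$ and $\max w_m<e^{m(P_*-\delta)}$. Let $\cN\subset\cN_0$ be an open neighborhood of $f$ on which the last two inequalities hold and $P^*>P_*-\eps$. This is the only place where the continuity of $P^*$ is used. For $g\in\cN$ and $k\ge1$,
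\begin{equation}\label{uniform}
e^{k(P_*-\eps)}<Z_k(g)\le Ce^{k(P_*+\eps)},\qquad \max w_k\le Ce^{k(P_*-\delta)}.
\end{equation}
We will prove that \emph{every smooth $f_0\in\cN$ satisfies $P(f_0)\ge P_*-\delta$}.

Fix $f_0$ and an integer $q\geq2$. Let $\ell\to\infty$ through multiples of $m$, and put
\[
n=A\ell,\quad n'=n-T\ell,\quad t=Tn,\quad R=\tfrac{1-\lambda}4\rho_0L^{-\ell},\quad r=R/20,\quad a=r^{K+1}.
\]
From now on, $C$ denotes constants independent of $\ell$ and of the random parameter.

Let $\{z_i\}$ be a maximal $r$-separated subset of $M$. It has at most $Cr^{-2d}$ points. Work in a fixed finite Darboux atlas. For $v$ in the unit ball of $\R^{2d}$, let $\tau_{i,v}$ be the time one map of the Hamiltonian $a\theta_i(x)\langle v,x-z_i\rangle$. Here $\theta_i$ is a bump function at scale $r$, equal to $1$ on $B(z_i,3.5r)$ and supported in $B(z_i,4r)$. Thus $\tau_{i,v}$ is a translation of length $a|v|$ on $B(z_i,3r)$, and it is $Cr$-close to the identity in $C^K$.

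Let $\xi=(\xi_i)$ be independent uniform vectors in the unit ball. Let $\tau_\xi$ be the composition of the maps $\tau_{i,\xi_i}$ in a fixed order, and let $g_\xi=f_0\circ\tau_\xi$. The supports have bounded overlap and $a\ll r$. So only boundedly many factors act near any given point, and the following hold.
\begin{itemize}
\item[(R1)] $g_\xi\to f_0$ in $C^K$ as $\ell\to\infty$, uniformly in $\xi$. In particular $g_\xi\in\cN$.
\item[(R2)] $g_\xi(x)$ does not depend on $\xi_i$ if $x\notin B(z_i,5r)$.
\item[(R3)] If $x\in B(z_i,2r)$ and all parameters except $\xi_i$ are fixed, the distribution of $g_\xi(x)$ has density at most $Ca^{-2d}$.
\end{itemize}
For (R3), note that $\xi_i$ acts by a translation, followed by a volume preserving map independent of $\xi_i$.

Call $I=(i_1,\dots,i_q)$ \emph{spread} if the points $z_{i_j}$ are pairwise more than $10r$ apart. Let $g^I_\xi$ be the map obtained by setting $\xi_{i_1},\dots,\xi_{i_q}$ equal to $0$. Fix an $L^{-3t}$-dense set $\mathcal Y\subset M$ with at most $CL^{6dt}$ points. Define
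\[
X(\xi)=\sum_{I\text{ spread}}\ \sum_{p\in\mathcal Y}\ \prod_{j=1}^q\int_{\Delta\cap B(z_{i_j},2r)}\Psi_{n'}\big(g^I_\xi,\,g_\xi(x)\big)\,dx,
\]
where $\Delta=W^u_{g^I_\xi}(p,5\rho_0)$ carries its induced volume.

\subsection*{Step 2: the mean of $X$}

Fix $I$, $p$ and the parameters outside $I$. This fixes $g^I_\xi$ and $\Delta$. By (R2), the $j$-th factor depends only on $\xi_{i_j}$, so the factors are independent. By (R3) and Fubini's theorem, each has mean at most $Ca^{-2d}\int_M\Psi_{n'}(g^I_\xi,x)\,dx$. Then (R1) and Lemma~\ref{yomdin} give
\begin{equation}\label{mean}
\mathbb E X\le CL^{6dt}\Big(Cr^{-2d}a^{-2d}e^{n'(P(f_0)+\delta/2)}\Big)^q.
\end{equation}

\subsection*{Step 3: many unrelated orbits on one leaf}

Fix any $\xi$ and put $g=g_\xi$. By \eqref{uniform}, some ball of radius $\rho_0$ in a leaf contains an $n$-separated set $E_0$ of total weight $\sum_{E_0}w_n\ge e^{n(P_*-\eps)}$.

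\begin{lemma}\label{loss}
Let $E'\subset E_0$ and $0\le k\le n-\ell$. Suppose that any two points of $g^kE'$ at $\dist^u$-distance at most $2\rho_0$ are in fact at distance at most $\rho_0L^{-\ell}$. Then $\sum_{E'}w_n\le Ce^{n(P_*-3\eps)}$.
\end{lemma}

\begin{proof}
Group $E'$ at time $k$. At time $k+\ell$, each group is still within $\rho_0$ of its leader. By \eqref{uniform},
\[
\sum_{E'}w_n\le Z_k\cdot\max w_\ell\cdot Z_{n-k-\ell}\le Ce^{n(P_*+\eps)-\delta\ell}.
\]
Finally, $\delta\ell>4\eps n$.
\end{proof}

Suppose $y,y'$ lie on one leaf with $\dist^u(y,y')\le2\rho_0$, and that for some $k\ge1$ each of them is within $R$ of its own image under $g^{-k}$. By (U1),
\[
\tfrac{1+\lambda}2\dist^u(y,y')\le\dist(y,y')\le2R+\lambda\dist^u(y,y').
\]
So $\dist^u(y,y')\le\rho_0L^{-\ell}$. Therefore Lemma~\ref{loss} applies to $\{y\in E_0:\dist(y,g^ky)\le R\}$ whenever $k\neq0$ and $-t\le k\le n'$. We use it at time $0$ if $k<0$, and at time $k$ if $k>0$. It also applies, at time $0$, to the intersection of $E_0$ with any ball of radius $R$.

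By \eqref{block}, the points with $w^m_n>e^{3\eps n}w_n$ have total weight at most $e^{n(P_*-2\eps)}$. Remove these points and the $O(n)$ sets of recurrent points above. We are left with a set $E\subset E_0$ of weight $W\ge\frac12e^{n(P_*-\eps)}$, whose points satisfy
\begin{gather}
\dist(y,g^ky)>R\qquad(-t\le k\le n',\ k\ne0),\label{nonrec}\\
w^m_n(y)\le e^{3\eps n}w_n(y).\label{sat}
\end{gather}

Give $(y_1,\dots,y_q)\in E^q$ the weight $\prod_jw_n(y_j)$. Call it \emph{free} if $\dist(y_j,g^ky_{j'})>R$ for all $j\ne j'$ and $-t\le k\le n'$. By the estimate for balls, the tuples that are not free have weight at most $Cn\,e^{n(P_*-3\eps)}W^{q-1}\le W^q/2$.

For each free tuple, choose indices $i_j$ with $\dist(y_j,z_{i_j})\le r$. The resulting $I$ is spread. By the pigeonhole principle, some $I$ is chosen by free tuples of total weight at least $\frac12(r^{2d}W/C)^q$. Fix this $I$. Let $E_j$ be the set of $y\in E$ with $\dist(y,z_{i_j})\le r$ and
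\begin{equation}\label{avoid}
\dist(g^ky,z_{i_{j'}})>19r\qquad(1\le j'\le q,\ -t\le k\le n',\ k\ne0).
\end{equation}
By freeness and \eqref{nonrec}, those tuples lie in $E_1\times\dots\times E_q$. Hence
\begin{equation}\label{heavy}
\prod_{j=1}^q\sum_{y\in E_j}w_n(y)\ge\tfrac12\big(r^{2d}W/C\big)^q.
\end{equation}

\subsection*{Step 4: a lower bound for $X$}

Put $g'=g^I_\xi$. We first move the sets $E_j$ to a leaf of $g'$. Choose $\bar y\in E_1$ and $p\in\mathcal Y$ with $\dist(p,\bar y)\le L^{-3t}$, and let $p_k=g'^{-k}p$. Let $y\in\bigcup_jE_j$. By \eqref{avoid} and (R2), the backward orbits of $y$ and of $\bar y$ up to time $t$ are the same for $g$ and $g'$. They stay within $3\rho_0$ of $(p_k)$. The second part of (U2), applied to $g$, gives
\[
\dist(g^{-t}y,p_t)\le2\rho_0\prod_{k=1}^t\beta(p_k)^{-1}+L^{-2t}.
\]
The first part of (U2), applied $t$ times to $g'$, then gives
\[
\dist(y,W^u_{g',loc}(p))\le2\rho_0\lambda^t+L^{-t}\le L^{-2n}.
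\]
So there is $y'\in W^u_{g'}(p,4\rho_0)$ with $\dist(y,y')\le L^{-2n}$.

Let $s=e^{-5\eps n}$ and $\Delta=W^u_{g'}(p,5\rho_0)$. Let $\Delta_y\subset\Delta$ be the preimage under $g^n$ of the intrinsic ball of radius $s$ about $g^ny'$ in $g^n\Delta$. Since $\Delta$ is tangent to $\mathcal C$, this ball has volume at least $s^u/C$, and
\begin{equation}\label{close}
\dist(g^kx,g^ky)\le s\lambda^{n-k}+L^{-n}\le 2s\qquad(x\in\Delta_y,\ 0\le k\le n).
\end{equation}
Two distinct points of $E$ are at distance at least $\rho_0/2L$ at some time in $[0,n]$. So the sets $\Delta_y$ are pairwise disjoint.

For $k\le n'$, the middle term of \eqref{close} is less than $r$. Hence, if $y\in E_j$, then $\Delta_y\subset B(z_{i_j},2r)$. Also, $g=g'$ near $g^kx$ for $x\in\Delta_y$ and $1\le k\le n'$. Bounding the other $T\ell$ iterates trivially, we get
\begin{equation}\label{cut}
\Psi_n(g,x)\le L^{(2d+1)T\ell}\,\Psi_{n'}(g',gx)\qquad(x\in\Delta_y).
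\end{equation}

Next we compare $\Phi_n(x)$ with $\Phi_n(y)$, both for $g$. By \eqref{compare} and \eqref{sat},
\[
\prod_{i<n/m}\Phi_m(g^{im}y)\le C_0^{n/m+1}e^{3\eps n}\Phi_n(y)\le C_0e^{4\eps n}\Phi_n(y).
\]
Identify nearby tangent spaces by parallel transport. By \eqref{close} and the uniform $C^2$ bound, $\wedge Dg^m$ differs by at most $Cs$ at $g^{im}x$ and $g^{im}y$. All these maps have norm at least $1$. Expanding the product, we find
\[
\|\wedge Dg^n(x)-\wedge Dg^n(y)\|\le\big((1+Cs)^{n/m}-1\big)\,C_0e^{4\eps n}\Phi_n(y)\le\tfrac12\Phi_n(y).
\]
Thus $\Phi_n(x)\ge\frac12\Phi_n(y)$.

Both $g$ and $g'$ tend to $f_0$, so the tangent spaces of the discs $g^k\Delta$ are uniformly $o(1)$-close to $E^u_g$. By \eqref{close}, the Jacobian of $g^n|\Delta$ at $x$ is $e^{o(n)}J^u_n(y)$, and $S_n\psi(x)=S_n\psi(y)+o(n)$. Using \eqref{compare} and $u\le d$, we obtain
\[
\int_{\Delta_y}\Psi_n(g,x)\,dx\ge e^{-(5d+1)\eps n}w_n(y).
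\]
Combine this with \eqref{heavy} and \eqref{cut}. For every $\xi$,
\begin{equation}\label{lower}
X(\xi)\ge\tfrac12\Big(C^{-1}r^{2d}L^{-(2d+1)T\ell}e^{n(P_*-(5d+2)\eps)}\Big)^q.
\end{equation}

Finally, compare \eqref{mean} and \eqref{lower}. Take logarithms, divide by $qn$ and let $\ell\to\infty$. Since $P(f_0)\ge-\log L$, the result is
\[
P_*-(5d+2)\eps\le P(f_0)+\frac\delta2+\frac{C_1}A+\frac{6dT\log L}q.
\]
Let $q\to\infty$. By the choice of $A$ and $\eps$, we get $P(f_0)\ge P_*-\delta$.\qed

\section{Creation of hyperbolic sets: proofs of Propositions \ref{horse} and \ref{periodic}}

We will close exponentially many orbit segments with a single perturbation, and make all of them hyperbolic with a second one. In this section the metric is compatible with $\omega$, and $J$ is the associated almost complex structure.

\subsection{Perturbation tools}

Cutting off a linear or quadratic Hamiltonian at a small scale $\sigma$ gives the following \emph{elementary perturbations}. These are smooth symplectomorphisms supported in $B(z,\sigma)$. For small $\eta$, they can send $z$ to any point of $B(z,\eta\sigma)$, or fix $z$ with any symplectic derivative $\eta$-close to the identity. They are $C\eta$-close to the identity in $C^1$ and have $C^2$ norm at most $C/\sigma$, where $C$ depends only on $M$.

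The first lemma replaces the linear algebra in Pugh's closing lemma \cite{PR}. The normalization in its proof is that of Gurvits and Samorodnitsky \cite{GS}.

\begin{lemma}\label{pugh}
Let $B_0,\dots,B_{N-1}$ be the closed unit balls of Euclidean norms on $\R^{2d}$. There are $b_k>0$ such that $Q=\sum_kb_kB_k$ contains $\sqrt{N/2d}\;b_kB_k$ for each $k$. Moreover, any two points $p_0,p_N\in Q$ are joined by points $p_k\in Q$ with $p_{k+1}-p_k\in2b_kB_k$.
\end{lemma}

\begin{proof}
Write the support function of $B_k$ as $\langle A_kv,v\rangle^{1/2}$, with $A_k$ positive definite. The function $\log\det\sum_ke^{s_k}A_k$ tends to $+\infty$ at infinity on the hyperplane $\sum s_k=0$, so it has a minimum there. At this minimum put $b_k^2=e^{s_k}$ and $S=\sum b_k^2A_k$. The numbers $\operatorname{tr}(b_k^2A_kS^{-1})$ are all equal, and their sum is $2d$. Hence $b_k^2A_k\le\frac{2d}NS$. The support function of $Q$ therefore satisfies
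\[
\sum_jb_j\langle A_jv,v\rangle^{1/2}\ge\langle Sv,v\rangle^{1/2}\ge\sqrt{N/2d}\;b_k\langle A_kv,v\rangle^{1/2}.
\]
For the last assertion, write $p_0$ and $p_N$ as sums of elements of the sets $b_kB_k$, and exchange the summands one at a time.
\end{proof}

\begin{lemma}\label{steer}
Given $L$ and a small $\eta>0$, there is $c>0$ with the following property. Let $\Pi=A_\ell\cdots A_1$, with $\ell\geq 2$, be a product of symplectic linear maps of norm at most $L$. Let $V,V'$ be Lagrangian subspaces, and assume that $\tau=e^{-\eta\ell}\|(\Pi|V)^{-1}\|\le c$. Then there are symplectic maps $S_j$ with $\|S_j-\mathrm{Id}\|\le3\eta$ such that $\tilde\Pi=A_\ell S_\ell\cdots A_1S_1$ satisfies
\[
\tilde\Pi V'=\Pi V\qquad\text{and}\qquad\|(\tilde\Pi|V')^{-1}\|\le\tau/c.
\]
\end{lemma}

\begin{proof}
Let $V_j=A_{j-1}\cdots A_1V$. First let $S_j$ multiply $V_j$ by $e^\eta$ and $JV_j$ by $e^{-\eta}$, and call the resulting product $\Pi_0$. It maps $V$ to $\Pi V$, expanding by at least $1/\tau$. Being symplectic, it has $d$ singular values at least $1/\tau$ and $d$ singular values at most $\tau$. Let $W$ be the Lagrangian spanned by the contracted singular directions, and let $U=\Pi_0(W^\perp)$.

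There are an orthonormal basis $(e_k)$ of $W$ and angles $\theta_k$ such that $V'$ is spanned by the vectors $e^{\theta_kJ}e_k$. So for some $|\theta|\le\eta$, the space $V''=e^{\theta J}V'$ makes an angle with $W$ whose sine is at least $c_1=c_1(\eta,d)\in(0,1)$. Then $\Pi_0$ expands $V''$ by at least $c_1/\tau$.

A unit vector $v$ in $\Pi_0V$ or in $\Pi_0V''$ has $|\Pi_0^{-1}v|\le\tau/c_1$. Hence its component orthogonal to $U$ has length at most $\tau^2/c_1$. Thus a unitary map $O(\tau^2/c_1)$-close to the identity sends $\Pi_0V''$ to $\Pi V$. Absorb $e^{\theta J}$ into $S_1$, and absorb this unitary map, conjugated by $A_\ell$, into $S_\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{horse}}

Fix a neighborhood $\cU$ of $f$ on which $\|Dg^{\pm1}\|<L$, with $L>2$. Take $\eta<\log L$ so small that composing $f$ with disjointly supported elementary perturbations of parameter $3\eta$ gives a map in $\cU$. Let $\gamma>0$ be small and put $\eps=\eta\gamma/4$.

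Let $E^+$ and $E^0$ be the Oseledets bundles of $\mu$ for the positive and the zero exponents. Choose measurably a Lagrangian $V_x$ with $E^+_x\subset V_x\subset E^+_x\oplus E^0_x$. There are a set $G$ of positive measure and constants $C_2,\rho>0$ such that, for $x\in G$, $j,k\ge0$ and $n\ge1$:
\begin{itemize}
\item[(G1)] $\|(Df^k|Df^jV_x)^{-1}\|\le C_2e^{\eps(j+k)}$;
\item[(G2)] the Bowen ball $B_n(x,\rho)$ has measure at most $C_2e^{-n(h_\mu-\eps)}$, and $S_n\psi(x)\ge n(\int\psi\,d\mu-\eps)-C_2$;
\item[(G3)] $\dist(x,f^nx)\ge C_2^{-1}e^{-\eps n}$.
\end{itemize}
Here (G1) follows from Oseledets' theorem, and (G2) from the theorems of Brin--Katok \cite{BK} and Birkhoff. For (G3) we use \cite{DW,Va}: for almost every $x$, the lower exponential growth rate in $j$ of the first return time of $x$ to $B_j(x,\rho)$ tends to $h_\mu$ as $\rho\to0$. Since $h_\mu>0$ and $B_j(x,\rho)\supset B(x,\rho L^{-j})$, the distance $\dist(x,f^nx)$ decays at most polynomially.

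\subsection*{Step 1: many first returns}

This step follows the ideas of the ergodic closing lemma \cite{Ma,Cr}. Define $\kappa$ by $(1+2\kappa)^{2d+2}=3/2$, and take $N$ with $\eta\kappa\sqrt{N/2d}\ge6$. Choose a non-periodic $\mu$-density point $x_0$ of $G$ such that $\mu(B(x_0,r))\ge r^{2d+1}$ for all small $r$. Almost every point of $G$ will do. Apply Lemma~\ref{pugh} to the norms $|Df^k(x_0)\,\cdot\,|$, $0\le k<N$, and put $Q_r=\exp_{x_0}(rQ)$.

The function $r^{-2d-2}\mu(Q_r)$ is upper semicontinuous and tends to infinity as $r\to0$. So, for a fixed small $r_0$, there are arbitrarily small $r$ at which it attains its maximum over $[r,r_0]$. For such $r$,
\[
\mu(Q_{sr})\le s^{2d+2}\mu(Q_r)\qquad(1\le s\le r_0/r).
\]
Hence $\hat Q=Q_{(1+2\kappa)r}$ satisfies $\mu(\hat Q)\le\frac32\mu(Q_r)$. The same inequality and the density property give $\mu(Q_r\setminus G)\le\frac14\mu(Q_r)$ for small $r$.

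The first return map to $\hat Q$ preserves $\mu$. So the points of $G\cap Q_r$ whose first return to $\hat Q$ lies in $Q_r$ have measure at least $\frac14\mu(Q_r)\ge2r^{2d+2}$. For some $n$, those with return time $n$ form a set $Y_0$ with $\mu(Y_0)\ge r^{2d+2}/n^2$. As $r\to0$ we have $n\to\infty$, because $x_0$ is not periodic. All estimates below are for small $r$.

Put $\ell=\lceil\gamma n\rceil$ and $\Theta=L^\ell$. By (G3), $1/r\le Ce^{\eps n}\le\Theta^{1/2}$, so $\mu(Y_0)\ge\Theta^{-d-2}$. Take a maximal $(n,\rho)$-separated subset of $Y_0$, and bound its size from below by (G2). Then apply the pigeonhole principle in the square of the bundle of Lagrangian subspaces of $TM$. We obtain an $(n,\rho)$-separated set $Y\subset Y_0$ with
\begin{equation}\label{count}
\#Y\ge\Theta^{-C_3}e^{n(h_\mu-\eps)},\qquad C_3=C_3(d),
\end{equation}
such that the pairs $(Df^{N+\ell}V_x,Df^nV_x)$, $x\in Y$, are within $\Theta^{-25}$ of each other, base points included. In particular, the orbits of the points of $Y$ are $\Theta^{-23}$-close up to time $N+\ell$.

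\subsection*{Step 2: the perturbation}

Fix $x_*\in Y$ and put $y_*=f^nx_*$. Lemma~\ref{pugh} gives points $p_0=y_*,p_1,\dots,p_N=x_*$ in $Q_r$. At scale $r$ the maps $f^k$, $k\le N$, are almost linear. So $\dist(f^kp_k,f^kp_{k+1})\le3b_kr$, and the ball of radius $\frac12\kappa\sqrt{N/2d}\;b_kr$ about $f^kp_k$ lies in $f^k(Q_{(1+\kappa)r})$. These balls are disjoint. In each of them, an elementary perturbation sends $f^kp_k$ to $f^kp_{k+1}$. Precomposing $f$ with these gives a map $g_1$ with $g_1^N(y_*)=f^N(x_*)$.

For $x\in Y$ and $N\le j<n$, the point $f^jx$ is outside $\bigcup_{k<N}f^k\hat Q$, since $n$ is the first return time. So it is at distance at least $r/C$ from the supports of these perturbations.

Apply Lemma~\ref{steer} to the maps $Df(f^jx_*)$, $N\le j<N+\ell$, with
\[
V=Df^NV_{x_*},\qquad V'=Dg_1^N(Df^nV_{x_*}).
\]
By (G1), $\tau\le C_2e^{\eps n-\eta\ell}$, which tends to $0$. Realize the maps $S_j$ by elementary perturbations in the balls $B(f^jx_*,\Theta^{-3})$.

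By (G3), $\dist(f^jx,f^kx)\ge\Theta^{-2}$ whenever $x\in Y$, $j\le N+\ell$ and $j<k\le n$. So these balls are pairwise disjoint, and they contain no point $f^kx$ with $x\in Y$ and $N+\ell\le k<n$. They are also disjoint from the previous supports. We obtain a smooth map $g\in\cU$ with $\|g\|_{C^2}\le\Theta^4$.

\subsection*{Step 3: shadowing}

To each sequence $(x^i)\in Y^{\Z}$ associate points $y_k$ and Lagrangians $V_k\subset T_{y_k}M$ by
\[
(y_{in+k},V_{in+k})=\begin{cases}\big(g^ky_*,\ Dg^k(Df^nV_{x_*})\big),&0\le k<N+\ell,\\ \big(f^kx^i,\ Df^kV_{x^i}\big),&N+\ell\le k<n.\end{cases}
\]
This is a pseudo-orbit for the action of $g$ on Lagrangians, with jumps at most $\Theta^{-25}$. Let $g_k=\exp_{y_{k+1}}^{-1}\circ g\circ\exp_{y_k}$. Then $|g_k(0)|\le\Theta^{-25}$, and $Dg_k(0)$ is $C\Theta^{-25}$-close to a symplectic map $A_k$ with $A_kV_k=V_{k+1}$. We obtain $A_k$ by composing $Dg(y_k)$ with a unitary map.

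Consider the inverses of products of the maps $A_k|V_k$. Over a full block $[in,(i+1)n)$, the norm is at most
\[
L^N\cdot(\tau/c)\cdot C_2e^{\eps n}\le\tfrac12.
\]
Over part of a block, it is at most $L^{N+\ell}C_2e^{\eps n}\le\Theta^2$. Hence
\[
\|(A_{k+j-1}\cdots A_k|V_k)^{-1}\|\le\Theta^4\,2^{2-j/n}.
\]
By symplectic duality, the forward products on the quotients $T_{y_k}M/V_k$ satisfy the same bound.

The operator $\mathcal L(v)_k=v_{k+1}-A_kv_k$ on bounded sequences is triangular for the splitting $V_k\oplus V_k^\perp$. Summing geometric series shows that its diagonal blocks have inverses of norm at most $Cn\Theta^4$. So $\|\mathcal L^{-1}\|\le\Theta^9$.

The map $\mathcal G(v)_k=v_{k+1}-g_k(v_k)$ satisfies $\|\mathcal G(0)\|\le\Theta^{-25}$, and $\|D\mathcal G-\mathcal L\|\le\Theta^{-10}$ on the ball of radius $\Theta^{-15}$. By the contraction principle it has a unique zero in this ball, and there $\|D\mathcal G^{-1}\|\le2\Theta^9$. This zero is a $g$-orbit shadowing $(y_k)$.

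By uniqueness, the orbit depends continuously on $(x^i)$. Distinct sequences give distinct initial points, since $Y$ is $(n,\rho)$-separated. So we have embedded the full shift on $Y$ in $(M,g^n)$. The union of these orbits is a compact invariant set. It is hyperbolic, by the uniform bound on $D\mathcal G^{-1}$ and Mather's criterion \cite{Mat}.

The uniform Bernoulli measure induces an ergodic hyperbolic measure $\nu$ of $g$ with $h_\nu(g)=\frac1n\log\#Y$. By (G2), $\int\psi\,d\nu\ge\int\psi\,d\mu-2\eps$. By Katok's theorem \cite{Ka}, in the form of \cite[Theorem 3.3]{ACW}, $g$ has horseshoes with entropy arbitrarily close to $h_\nu(g)$ or larger, all of whose invariant measures are arbitrarily close to $\nu$. With \eqref{count}, this gives
\[
\Ph(g)\ge h_\mu(f)+\int\psi\,d\mu-3\eps-2C_3\gamma\log L.
\]
As $\gamma$ and $\cU$ are arbitrary, the proposition follows.\qed

\subsection{Proof of Proposition \ref{periodic}}

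Let $\mu$ be an ergodic measure attaining the maximum in \eqref{Pc}. Write $\chi^+$ for the sum of all positive exponents, so that $\chi^c(\mu)=\chi^+(\mu)-\int\log J^u_1\,d\mu$.

Suppose first that $\mu$ is not periodic. Choose $G$ so that (G1) holds and, uniformly on $G$, the Birkhoff averages of $\psi-\log J^u_1$ converge and
\[
\frac1n\log\Jac(Df^n|V_x)\to\chi^+(\mu).
\]
Step 1 gives $Y_0\ne\emptyset$ with $n$ arbitrarily large, without using (G2) or (G3). Carry out Step 2 with $Y=\{x_*\}$, replacing the radius $\Theta^{-3}$ by one small enough for the required disjointness. This needs only $C^1$ regularity.

The point $y_*$ is then periodic for $g$. Its return map preserves the Lagrangian $Df^nV_{x_*}$ and expands it by at least $2$, as in Step 3. So the orbit $O$ of $y_*$ is hyperbolic. The Jacobian on this Lagrangian is at least $L^{-2d(N+\ell)}\Jac(Df^n|V_{x_*})$, so
\[
\chi^+(\mu_O)\ge\chi^+(\mu)-2d\gamma\log L-o(1).
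\]
The orbit $O$ coincides with the segment from $x_*$ except at $N$ points, and $J^u_1$ depends continuously on the diffeomorphism. Taking $\gamma$ and $\cU$ small gives the conclusion.

Now suppose that $\mu$ is periodic. By the symplectic Franks lemma with linearization \cite{BCF2}, after a small perturbation we may assume that the map is linear near the orbit, and that the eigenvalues of modulus one are simple and are not roots of unity. This changes $\chi^c(\mu)$ as little as we wish. If the orbit is hyperbolic, we are done. Otherwise, arbitrarily close to it there are periodic circles on which the return map is an irrational rotation. They carry non-periodic ergodic measures with the same exponents as the orbit, and the previous argument applies to these measures.\qed

\end{document}
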